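\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title{High Distance Curves with Few Intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given integers $g$, $p$ and $k\geq 3$, we determine the least possible intersection number of two curves at distance $k$ in the curve graph of a genus $g$ surface with $p$ marked points, up to a factor $C^k$ with $C$ an absolute constant. Without marked points the answer is $g^{k-2}/(\log g)^{k-3}$. For every $k\geq 4$ this is of smaller order than the bound $g^{k-2}$ of Aougab and Taylor. It follows that the optimal Lipschitz constant of the systole map from Teichm\"uller space to the curve graph is $1/(\log g-\log\log g+O(1))$.
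\end{abstract}
\maketitle

\section{Introduction}

Many arguments about the curve graph begin with the observation that distant curves must cross often. For example, in \cite{He} Hempel shows that two curves at distance $k\geq 2$ meet at least $2^{(k-2)/2}$ times. Aougab \cite{Ao} and Bowditch \cite{Bo} found versions of this inequality that improve with the genus, and used them to prove that curve graphs are uniformly hyperbolic. This raises the problem of finding the sharp inequality, that is, the order of growth of the least intersection number $I_k$ of two curves at distance $k$.

For a closed surface of genus $g\geq 3$, Aougab and Huang show in \cite{AH} that $I_3=2g-1$. For any $\theta<1$ and all large $g$, Aougab \cite{Ao} proves that $I_k\geq (g^{\theta}/O(\log g))^{k-2}$. In the other direction, Aougab and Taylor \cite{AT1} construct geodesic rays which show that $I_k=O(g^{k-2})$, answering a question of Margalit. Small distances are studied further in \cite{BMW} and \cite{MP}. To our knowledge, the order of growth of $I_k$ has not been determined for any $k\geq 4$.

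We determine it for every $k$ and every surface. In the closed case, Theorem \ref{main} states that
$$C^{-k}\,\frac{g^{k-2}}{(\log g)^{k-3}}\ \leq\ I_k\ \leq\ C^{k}\,\frac{g^{k-2}}{(\log g)^{k-3}}.$$
In particular, curves at distance four can meet in $o(g^2)$ points. When there are marked points, the answer depends on the parity of $k$. We also obtain geodesic rays all of whose segments are optimal, and we find the reciprocal of the optimal Lipschitz constant of the systole map up to an additive constant. Gadre, Hironaka, Kent and Leininger \cite{GHKL} found it up to a multiplicative constant.

Our examples rest on the method that Blair, Tomova and Yoshizawa use in \cite{BTY} to build high distance bridge surfaces, which in turn comes from Evans \cite{Ev}. One twists repeatedly along multicurves, and shows that the property of circling around a component is handed down a path in the curve graph at a cost of one twisting stage per edge. Aougab and Taylor also iterate twists, each along a single curve. We twist along multicurves with about $\log g$ components, which is cheaper by a factor of $\log g$, and we follow what happens at a \emph{majority} of the components. This calls for two multicurves with only $O(g)$ crossings such that any half of the first and any half of the second fill the surface. Most of our work goes into constructing them.

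The lower bounds are in Section \ref{sec:fill}. Section \ref{sec:twist} contains the circling argument, and Section \ref{sec:main} contains the construction and the main theorem. The last section treats geodesics and Teichm\"uller space.

\section{Filling pairs and dual graphs}\label{sec:fill}

Throughout, $\Sigma$ is a closed oriented surface of genus $g$ with $p$ marked points, where $3g+p\geq 5$. The letter $C$ stands for a positive absolute constant, which may change from one occurrence to the next.

\begin{defin}
A \emph{curve} is a simple closed curve that misses the marked points and does not bound a disk with at most one marked point. A \emph{multicurve} is a union of disjoint curves. The \emph{curve graph} has a vertex for each isotopy class of curves and an edge for each pair of classes with disjoint representatives. We write $\dist$ for its metric and $i$ for geometric intersection number, and for $k\geq 3$ we set
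$$I_k=\min\{\,i(x,y) : \dist(x,y)\geq k\,\}.$$
\end{defin}

\begin{defin}
Let
$$\omega=2g+p-2,\qquad U=p+\frac{g}{\log(g+2)},\qquad V=p\,\omega+\Big(\frac{g}{\log (g+2)}\Big)^2.$$
\end{defin}

\begin{defin}
The \emph{faces} of two transverse multicurves $X$ and $Y$ are the components of $\Sigma-(X\cup Y)$. The multicurves intersect \emph{efficiently} if no face is an unmarked bigon. They \emph{fill} if every curve has positive intersection number with a component of $X$ or of $Y$.
\end{defin}

We use the following standard facts; see \cite{FM}. Multicurves that intersect efficiently realize the intersection numbers of all their components. Such multicurves fill if and only if no curve is disjoint from their union, and also if and only if each face is a disk with at most one marked point. Two curves fill if and only if their distance is at least three.

\begin{defin}
Suppose $X$ and $Y$ fill and intersect efficiently in $N$ points. The \emph{dual graph} $H(X,Y)\subset\Sigma$ has one vertex in each face, placed at the marked point if there is one, and one edge crossing each arc of $Y-X$.
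\end{defin}

The dual graph has $N$ edges and, by Euler's formula, $N+2-2g$ vertices. It has at least $p$ vertices, so
\begin{equation}\label{eq:three}
I_3\geq\omega .
\end{equation}
The surface $\Sigma-X$ deformation retracts to $H(X,Y)$. Hence an embedded cycle of length $m$ in $H(X,Y)$, pushed off the marked points, is a curve that misses $X$ and meets $Y$ in $m$ points. Indeed, a disk bounded by it with at most one marked point could not contain a component of $X$, and so would lie in $\Sigma-X$. Similarly, consider an embedded path of length $m$ between two marked vertices, with no marked vertex in its interior. The boundary of its neighborhood is a curve that misses $X$ and meets $Y$ in $2m$ points.

The idea of looking for short cycles in the dual graph is due to Aougab \cite{Ao}. We combine it with a theorem of Bollob\'as and Szemer\'edi \cite{BSz}: a graph with $N$ edges and $N-m$ vertices, where $m\geq 2$, has a cycle of length at most $CN(\log m)/m$.

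\begin{lemma}\label{lem:one}
For $k\geq 4$ we have $I_k\geq U I_{k-1}/C$.
\end{lemma}

\begin{proof}
Let $x$ and $y$ realize $I_k=N$. It suffices to find a curve $x'$ with $i(x,x')=0$ and $i(x',y)\leq CN/U$. If $g\geq 2$, a shortest cycle in $H(x,y)$ gives such a curve with $CN\log(g+2)/g$ in place of $CN/U$. Suppose $p\geq 3$. The graph $H(x,y)$ has at most two components, so one of them contains at least $\max\{2,p/2\}$ marked vertices. A walk around a spanning tree of this component has length at most $2N$, so two marked vertices are at distance at most $4N/p$. This gives a curve with $8N/p$ in place of $CN/U$. One of these two curves works unless $U$ is bounded by an absolute constant, and then we take $x'=x$.
\end{proof}

\begin{rmk}
The value of $I_k$ is the same if the distance is required to equal $k$. To see this, let $x$ and $y$ fill with $i(x,y)=N$. If $g=0$, one component of $H(x,y)$ is a tree with $N/2$ edges and at least three marked vertices, which gives a neighbor $x'$ of $x$ with $i(x',y)\leq 2N/3$. If $g\geq 1$, a cycle gives $i(x',y)<N$ unless $H(x,y)$ is a circle. In that case $g=1$ and $p\geq 2$, and a path gives a separating $x'$ with $i(x',y)\leq N$, whose dual graph cannot be a circle. So we can move $x$ one edge at a time, never increasing $i(x,y)$, until the pair no longer fills.
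\end{rmk}

When there are marked points, it can be more economical to take two steps at once.

\begin{lemma}\label{lem:two}
For $k\geq 5$ we have $I_k\geq V I_{k-2}/C$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:one} gives $I_k\geq U^2I_{k-2}/C$, and $V\leq p\omega+U^2$. So it is enough to assume $p\geq 1$ and prove that $I_k\geq p\omega I_{k-2}/11$.

Let $x$ and $y$ realize $I_k=N$, and put $w=11N/(p\omega^2)$. Tile $\Sigma$ by $N$ rectangles of size $1\times w$, one centered at each crossing, so that $x$ is the core of a flat cylinder of height $1$ and $y$ is the core of one of height $w$. The marked points are vertices of the tiling. They have cone angle at least $\pi$, and all other points have cone angle at least $2\pi$.

Remove the marked points, pass to the universal cover, and take the metric completion. The result is a CAT(0) space. Let $\delta$ be the least distance between two of the added points. The open balls of radius $\delta/2$ about the added points are disjoint. They therefore project to $p$ disjoint disks in $\Sigma$, each of area at least $\pi\delta^2/8$. Thus $(2\delta)^2\leq 32Nw/(\pi p)<11Nw/p=(w\omega)^2$.

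A geodesic of length $\delta$ between added points projects to an essential arc with endpoints at marked points. It consists of two radii of our disks, so it is embedded after a small perturbation. Since $3g+p\geq 5$, some boundary component $z$ of its neighborhood is a curve. This curve has representatives of length at most $2\delta+\epsilon$ for every $\epsilon>0$. Hence $i(z,y)\leq 2\delta/w<\omega$ and $i(z,x)\leq 2\delta<11N/(p\omega)$. By \eqref{eq:three} we have $\dist(z,y)\leq 2$, so $\dist(z,x)\geq k-2$ and $I_{k-2}\leq 11N/(p\omega)$.
\end{proof}

\section{The Multitwist Operator}\label{sec:twist}

For a multicurve $X$, let $\tau_X$ be the product of the \emph{fifteenth powers} of the Dehn twists about its components. Counting the crossings created in annuli about the components $x$ of $X$ gives
\begin{equation}\label{eq:twist}
i(\tau_X(y),z)\leq i(y,z)+15\sum_{x\subset X} i(y,x)\,i(x,z).
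\end{equation}

We measure circling in the universal cover, as in the annular projections of Masur and Minsky \cite{MM}. Fix a complete hyperbolic metric of finite area on the complement of the marked points, and represent curves by geodesics. We say that $y$ \emph{crosses} $x$ if $i(x,y)>0$.

\begin{defin}
For each curve $x$ choose a lift $\tilde x$ and a generator $t$ of its stabilizer. The endpoints of $\tilde x$ cut the circle at infinity into a left and a right interval. Identify each with $\mathbb R$ so that $t$ acts by adding $1$. A geodesic with left endpoint $a$ and right endpoint $b$ has \emph{twist} $b-a$. For a multicurve $Y$ crossing $x$, let $\tw_x(Y)$ be the set of twists of the lifts of its components that cross $\tilde x$. If $Y$ and $Z$ both cross $x$, let $d_x(Y,Z)$ be the diameter of $\tw_x(Y)\cup\tw_x(Z)$. A curve $z$ \emph{circles around $x$ with respect to $y$} if both $z$ and $y$ cross $x$ and $d_x(z,y)>3$.
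\end{defin}

The function $d_x$ satisfies the triangle inequality. The third part of the next lemma is the annular case of Behrstock's inequality \cite{Be}, and the proof follows an argument of Leininger recorded in \cite{Man}.

\begin{lemma}\label{lem:circle}
Suppose the curves $y$ and $z$ cross the curve $x$.
\begin{enumerate}
\item If $i(y,z)=0$, then $d_x(y,z)\leq 1$.
\item If $x$ is a component of $X$, then $d_x(y,\tau_X(y))\geq 13$.
\item If $z$ circles around $x$ with respect to $y$, then $z$ crosses $y$ and $d_y(z,x)\leq 4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let lifts $\tilde z$ and $\tilde y$ have endpoints $(a,b)$ and $(a',b')$. Then $\tilde z$ crosses $t^n\tilde y$ exactly when $n$ lies strictly between $a-a'$ and $b-b'$. The length of this interval is the difference of the twists, which proves (1).

For (2), suppose $\mu\geq 1$ components of $X$ are isotopic to $x$, and gather them in one annulus. Take the lift of $\tau_X$ that is the identity on the region just to the left of the strip about $\tilde x$. It commutes with $t$, and it agrees with $t^{\pm15\mu}$ on the region just to the right. So it fixes a point of the left interval and moves a point of the right interval by $\pm 15\mu$. For a homeomorphism of $\mathbb R$ commuting with the unit translation, any two displacements differ by less than $1$. Hence every twist changes by at least $13$.

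For (3), there are lifts $\tilde z$ and $\tilde y$ whose twists differ by more than $3$. We may assume that $\tilde z$ crosses $t^{-1}\tilde y$, $\tilde y$ and $t\tilde y$. So does $\tilde x$. Now use the coordinates belonging to $y$, carried to $\tilde y$ by a deck transformation. The geodesics $t^{\pm1}\tilde y$ lie on opposite sides of $\tilde y$. Each spans an interval of length at most $1$, because it is disjoint from its translates along $\tilde y$. Both $\tilde z$ and $\tilde x$ have an endpoint in each of these intervals, so their twists differ by at most $2$. By (1), $d_y(z,x)\leq 4$.
\end{proof}

\begin{defin}\label{def:seed}
A \emph{seed of type $(L_0,L_1)$ and size $N$} consists of multicurves $X_0$ and $X_1$, with $L_0$ and $L_1$ components, and curves $\alpha_0$ and $\alpha_1$, such that:
\begin{enumerate}
\item[(S1)] $i(\alpha_0,\alpha_1)\leq N$, and for all components $x_0\subset X_0$ and $x_1\subset X_1$,
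$$1\leq i(x_0,x_1)\leq \frac{N}{L_0L_1},\quad 1\leq i(\alpha_0,x_1)\leq \frac N{L_1},\quad 1\leq i(x_0,\alpha_1)\leq \frac N{L_0};$$
\item[(S2)] if, for $j=0,1$, $Z_j$ is either $\alpha_j$ or a union of at least $L_j/2$ components of $X_j$, then $Z_0$ and $Z_1$ fill;
\item[(S3)] $\alpha_j$ has intersection number at most $2$ with each component of $X_j$, and $0$ with at least one of them.
\end{enumerate}
\end{defin}

For example, a pair of filling curves $X_0=\alpha_0$, $X_1=\alpha_1$ is a seed of type $(1,1)$.

\begin{defin}
Given a seed, let $h_1$ be the identity, and for $j\geq 1$ let
$$X_{j+1}=\tau_{X_j}(X_{j-1}),\qquad h_{j+1}=\tau_{X_j}\circ h_j .$$
Read the subscripts of $L_j$ and $\alpha_j$ modulo $2$, and let $\gamma_j=h_j(\alpha_j)$.
\end{defin}

By induction, $h_j$ carries $\{X_0,X_1\}$ to $\{X_{j-1},X_j\}$, preserving the parity of the subscripts. So consecutive multicurves of the sequence always belong to a seed.

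\begin{defin}
Let $j\geq 1$ and let $x$ be a component of $X_j$. A curve $z$ is \emph{behind at $x$} if it crosses $x$ and $d_x(z,X_{j-1})\leq 5$. It is \emph{ahead at $x$} if it crosses $x$ and $d_x(z,X_{j+1})\leq 5$. It is \emph{behind $X_j$} (resp. \emph{ahead of $X_j$}) if it is behind (resp. ahead) at more than half of the components of $X_j$.
\end{defin}

The following lemma takes the place of the lemma in \cite[Section 3]{BTY} that passes circling from a curve to a disjoint curve.

\begin{lemma}\label{lem:step}
If $z$ is behind $X_j$ and $i(z,z')=0$, then $z'$ is not ahead of $X_j$, and $z'$ is behind $X_{j+1}$.
\end{lemma}

\begin{proof}
Suppose $z'$ is ahead of $X_j$. Two majorities overlap, so at some component $x$ the curve $z$ is behind and $z'$ is ahead. Then $d_x(X_{j-1},X_{j+1})\leq 5+1+5$, contrary to Lemma \ref{lem:circle}(2).

Let $Z$ be the union of the components of $X_j$ at which $z'$ is not ahead. We have shown that $Z$ contains at least half of them. Let $Z'$ be the union of the components of $X_{j+1}$ at which $z'$ is not behind, and suppose that it also contains at least half. Take any components $x\subset Z$ and $y\subset Z'$. They cross by (S1). If $z'$ crosses $x$, then $d_x(z',X_{j+1})>5$, so $z'$ circles around $x$ with respect to $y$. By Lemma \ref{lem:circle}, $z'$ crosses $y$ and $d_y(z',X_j)\leq 4+1$, contrary to the choice of $y$. Thus $z'$ does not cross $x$, and by symmetry it does not cross $y$. Hence $Z$ and $Z'$ do not fill, which contradicts (S2).
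\end{proof}

\begin{lemma}\label{lem:chain}
Given a seed of size $N$, let $\Pi_j=\prod_{l=1}^{j}(N/L_l)$. Every component $x$ of $X_j$ satisfies $i(\alpha_0,x)\leq 2\cdot 16^j\,\Pi_j$, and for $n\geq 1$,
$$\dist(\alpha_0,\gamma_n)\geq n+2,\qquad i(\alpha_0,\gamma_n)\leq 5\cdot 16^n\,N\,\Pi_{n-1}.$$
\end{lemma}

\begin{proof}
For $n=1$ the distance bound follows from (S2). Let $n\geq 2$ and suppose that the bound fails. Allowing repetitions, there are curves $\alpha_0=z_0,z_1,\dots,z_{n+1}=\gamma_n$ with $i(z_j,z_{j+1})=0$. By (S2), $z_1$ crosses more than half of the components $x$ of $X_1$. At each of these, (S1), (S3) and Lemma \ref{lem:circle}(1) give $d_x(z_1,X_0)\leq 3$. So $z_1$ is behind $X_1$. In the same way, $z_n$ is ahead of $X_{n-1}$. By Lemma \ref{lem:step} and induction, $z_{n-1}$ is behind $X_{n-1}$. The same lemma then says that $z_n$ is not ahead of $X_{n-1}$, a contradiction.

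Let $m_j$ be the largest intersection number of $\alpha_0$ with a component of $X_j$. Then $m_0\leq 2$ and $m_1\leq N/L_1$. A component of $X_{j-1}$ meets $X_j$ at most $N/L_{j+1}$ times, so \eqref{eq:twist} gives
\begin{equation}\label{eq:rec}
m_{j+1}\leq m_{j-1}+15\,(N/L_{j+1})\,m_j .
\end{equation}
Since $N\geq L_0L_1$, the numbers $\Pi_j$ are nondecreasing, and $m_j\leq 2\cdot16^j\Pi_j$ follows by induction. Finally, $h_j(\alpha_n)$ meets $X_j$ at most $\max\{N,2L_j\}\leq 2N$ times, so
$$i(\alpha_0,h_{j+1}(\alpha_n))\leq i(\alpha_0,h_j(\alpha_n))+30Nm_j.$$
Summing over $1\leq j\leq n-1$ and using $i(\alpha_0,\alpha_n)\leq N$ gives the last inequality.
\end{proof}

\section{Main Theorem}\label{sec:main}

We now need seeds of size $O(g)$ with many components. We begin with a fine grid on a fixed surface of genus two.

\begin{defin}
Let $S_0$ be the flat surface obtained from two copies of $\mathbb R^2/\mathbb Z^2$ by slitting each along the segment from $(0,0)$ to $(\frac12,\frac12)$ and gluing crosswise. Given a positive integer $r\equiv 3 \pmod 4$, let $y_0,y_1\subset S_0$ be the preimages of the closed geodesics
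$$\{(\xi,\eta):\xi-r\eta\in\tfrac12+\mathbb Z\},\qquad \{(\xi,\eta):r\xi-\eta\in\tfrac12+\mathbb Z\}.$$
A point over which $\xi-r\eta$ and $r\xi-\eta$ are both integers is a \emph{center}. A lift of $y_0$ or $y_1$ to the universal cover $\tilde S_0$ is a \emph{line}.
\end{defin}

Note that the metric on $S_0$ does not depend on $r$. Each of the two geodesics crosses the slit $(r-1)/2$ times, an odd number, so $y_0$ and $y_1$ are connected. All their crossings have the same sign, so they are nonseparating. Each face contains one center and lies within distance $1/(r-1)$ of it. The two cone points are centers. Their faces are octagons, and the other faces are quadrilaterals.

The space $\tilde S_0$ is CAT(0), and each line divides it into two convex halves. The geodesic between two centers is made of straight segments between centers, and it crosses no line twice. A segment with displacement $(\xi,\eta)$ crosses $|\xi-r\eta|+|r\xi-\eta|$ lines. Thus the number $m$ of lines separating two centers at distance $D$ satisfies
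\begin{equation}\label{eq:lines}
(r-1)D\leq m\leq 2rD .
\end{equation}

The next lemma uses the congruence argument of Margulis \cite{Mar} and of Buser and Sarnak \cite{BS}. Deducing surjectivity from large girth is also a known device; see \cite{BG}.

\begin{lemma}\label{lem:cover}
There is a constant $c\in(0,\frac12)$, independent of $r$, with the following property. For every $Q$ sufficiently large in terms of $r$, there are a prime $P\in[Q,2Q]$ and a regular cover $S\to S_0$ with group $G=\mathrm{PSL}_2(\mathbb F_P)$ such that, with $\rho=c\log P$:
\begin{enumerate}
\item every loop in $S$ of length at most $10\rho$ is null-homotopic;
\item distinct lines at distance at most $10\rho$ project to distinct curves in $S$;
\item for $j=0,1$, the preimage $Y_j\subset S$ of $y_j$ has connected complement.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix generators of $\pi=\pi_1(S_0)$ and a faithful representation of $\pi$ in $\mathrm{SL}_2$ of a number field, for instance an arithmetic Fuchsian one. By the Chebotarev density theorem, for large $Q$ some prime $P\in[Q,2Q]$ splits completely in this field. Reduction modulo a prime over $P$ gives a homomorphism $\pi\to G$. Call its kernel $K$. A nontrivial element of word length $l$ has a matrix $M\neq\pm I$. After denominators are cleared, the entries of $M\mp I$ are algebraic integers with norms of absolute value at most $e^{Cl}$. If the element lies in $K$, then $P$ divides a nonzero one of these norms, so $l\geq(\log P)/C$. The group $\pi$ is quasi-isometric to $\tilde S_0$, so (1) holds for small $c$.

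For (2), we need only consider two lifts of the same $y_j$. Write them as $u\tilde y$ and $uh\tilde y$, where $\tilde y$ is a fixed lift with stabilizer $\langle t\rangle$. If they are at distance at most $10\rho$, we can choose $u$ and $h$ so that $h$ has word length at most $C\rho+C_r$, where $C_r$ depends only on $r$. Suppose they project to the same curve. Since $K$ is normal, $h\in K\langle t\rangle$, and so $[h,t]\in K$. For $c$ small and $Q$ large, this commutator is too short to be nontrivial. Hence $h$ lies in the centralizer $\langle t\rangle$ of $t$, and the lines coincide.

By Dickson's theorem, a proper subgroup of $G$ is metabelian or has order at most $60$. The group $\pi_1(S_0-y_j)$ is free and nonabelian, and any fixed finite subset of it injects into $G$ when $Q$ is large. So it maps onto $G$. This shows that the cover corresponding to $K$ has group $G$, and it proves (3).
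\end{proof}

Let $1\leq L_0,L_1\leq\rho$. From the center of an octagon in $S$, draw a geodesic parallel to $Y_1$ that crosses $Y_0$ exactly $L_0$ times, and a geodesic parallel to $Y_0$ that crosses $Y_1$ exactly $L_1$ times, both ending at centers. Choose them to leave the octagon through sides that are separated by three corners in one direction and five in the other. Their union $\nu$ is a geodesic of length at most $\rho$. By Lemma \ref{lem:cover}, it meets no face and no curve twice.

\begin{defin}
A \emph{coloring} assigns to each component of $Y_j$ one of $L_j$ colors, with separate sets of colors for $j=0$ and $j=1$. A \emph{selection} is a choice of at least half of the colors from each set. Its \emph{cells} are the components of the complement of the curves with selected colors.
\end{defin}

\begin{lemma}\label{lem:color}
There is an $r$ such that, for all large $Q$ and all $1\leq L_0,L_1\leq\rho$, some coloring has the following properties.
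\begin{enumerate}
\item The arc $\nu$ crosses one curve of each color.
\item Every cell of every selection is the injective image of a convex open disk in $\tilde S_0$ of diameter less than $2\rho$.
\item Let $n=|Y_0\cap Y_1|$. Each color of $Y_0$ meets each color of $Y_1$ in at least $n/(2L_0L_1)$ and at most $2n/(L_0L_1)$ points.
\end{enumerate}
\end{lemma}

\begin{proof}
Color the curves that meet $\nu$ so that (1) holds. Color all other curves independently and uniformly at random.

Consider pairs of centers in $\tilde S_0$ whose distance lies in $[\rho,\rho+1]$. Up to the action of $\pi_1(S)$, there are at most $C_rP^3e^{C\rho}=C_re^{C_1\rho}$ such pairs, where $C_r$ depends only on $r$ and $C_1$ does not depend on $r$. By \eqref{eq:lines}, such a pair is separated by at least $(r-1)\rho$ lines. These project to distinct curves by Lemma \ref{lem:cover}(2), and at most $2\rho$ of those curves meet $\nu$. For a fixed selection, the probability that none of them is selected is at most $2^{-(r-3)\rho}$. There are at most $4^\rho$ selections. Fix $r$ with $(r-5)\log 2>C_1$. Then, with probability tending to $1$, every such pair is separated by a selected line for every selection.

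In that event, consider a component of the complement of the selected lines. It is convex. Any two of its centers are joined by a chain of its centers with steps of length at most $1$. So its centers are pairwise less than $\rho$ apart, and its diameter is less than $2\rho$. By Lemma \ref{lem:cover}(1) it embeds in $S$. This is (2).

Now $r$ is an absolute constant, so $n$ is comparable to $P^3$. Elements of $G$ have order at most $P$, so each curve contains at most $CP$ crossings. In particular, at most $C\rho P$ crossings lie on curves that meet $\nu$. Each remaining crossing receives a given pair of colors with probability $1/(L_0L_1)$, and two such events are independent unless the crossings share a curve. The count in (3) therefore has variance at most $CPn$. By Chebyshev's inequality, the probability that (3) fails for some pair of colors is at most $C\rho^6P/n$, which tends to $0$.
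\end{proof}

It remains to correct the genus, to make each color into a single curve, and to insert the marked points.

\begin{prop}\label{prop:seed}
There are absolute constants $c_0>0$ and $g_0$ such that, if
$$g\geq g_0,\qquad 1\leq L_0,L_1\leq c_0\log g,\qquad (p+1)L_0L_1\leq g,$$
then $\Sigma$ has a seed of type $(L_0,L_1)$ and size $Cg$.
\end{prop}

\begin{proof}
Take $Q=g^{1/100}$ and $c_0=c/100$, and let $S$ be colored as in Lemma \ref{lem:color}. All estimates below hold for $g$ large. We ignore the marked points until the end of the proof.

\medskip

\noindent Claim 1: There are an arc $\sigma\subset S$ meeting at most $C\rho$ curves, and a cover $\Sigma\to S$ of genus $g$ and degree $q\geq P^{90}$ branched only over $\partial\sigma$, with the following properties.
\begin{itemize}
\item Each component of the preimage of a cell is a disk, and maps with degree at most $2$.
\item Each component of $Y_0$ or $Y_1$ that misses $\sigma$ has connected preimage.
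\item The preimages of $Y_0$ and $Y_1$ have at most $P^7$ components in all, and each maps to its image with degree at least $q/P^8$.
\end{itemize}

\noindent Proof: Let $q$ be the largest integer such that $q\equiv 1\pmod{2r|G|}$ and $q|G|+1\leq g$. Then $q\geq P^{90}$, and $s=g-q|G|-1$ is less than $2r|G|^2\leq CP^6$. Pull back the class $d\xi$ from the torus to $S$. On a suitably oriented component $y$ of $Y_0$ or $Y_1$, its value $m_y$ is a positive divisor of $2r|G|$ with $m_y\leq 2rP$. Reducing the class modulo $q$ gives a cyclic cover of $S$ of genus $q|G|+1$, in which every $y$ has connected preimage.

Let $\sigma$ be a geodesic of length between $3\rho$ and $4\rho$ whose endpoints are centers not on $\nu$. It is embedded, it meets at most $8r\rho$ curves, each of them once, and no cell contains both of its endpoints. The deck group indexes its lifts by $\mathbb Z/q$. If $s>0$, choose $2s$ lifts whose indices are pairwise at cyclic distance at least $\lfloor q/2s\rfloor$. Group them in pairs, slit along them, and reglue each pair crosswise. Each regluing adds one to the genus, so we obtain a branched cover $\Sigma$ of genus $g$. A cell contains at most one branch value and all local degrees are at most $2$, which gives the first property. The second is clear.

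If $y$ meets $\sigma$, its preimage has at most $s+1$ components, so there are at most $CP^3+8r\rho(s+1)\leq P^7$ components in all. One trip around $y$ changes the index of a lift of $\sigma$ by $m_y$. So at least $\lfloor q/2s\rfloor/(2rP)\geq q/P^8$ trips separate consecutive visits to reglued slits. This gives the third property. $\square$

\medskip

We give $\Sigma$ the lifted curves, colors, faces and cells, and we now choose arcs along which to join the curves. Call two components of $Y_j$ \emph{adjacent} if they have sides on a common face of $S$. Each curve is adjacent to at most $CP$ others, whereas by Lemma \ref{lem:color}(3) each color is used on at least $P^{3/2}$ curves. Hence, given any two components of $Y_j$ and any of its colors, there is a third component of that color which misses $\sigma$ and is adjacent to neither. We can therefore choose:
\begin{enumerate}
\item[(a)] for each color, a tree whose vertices are the curves of that color that miss $\sigma$, and whose edges are nonadjacent pairs;
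\item[(b)] for each curve that meets $\sigma$, a nonadjacent partner of the same color that misses $\sigma$;
\item[(c)] for $j=0,1$ and $1\leq l<L_j$, a nonadjacent pair of components of $Y_j$ with the $l$th and $(l+1)$st colors.
\end{enumerate}
For each of these pairs $y,y'\subset Y_j$, Lemma \ref{lem:cover}(3) provides an arc from $y$ to $y'$ with interior in $S-Y_j$. Choose one that misses the centers and crosses $Y_{1-j}$ as few times as possible. It crosses $Y_{1-j}$ at least once, and it meets no face twice. Only its first face has a side on $y$, and only its last face has a side on $y'$.

We choose one lift to $\Sigma$ of $\nu$ and of each arc of type (a) or (c). For an arc of type (b), we choose one lift starting on each component of the preimage of the curve that meets $\sigma$. Call two faces of $\Sigma$ \emph{linked} if they share a side or lie in a common cell of some selection.

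\medskip

\noindent Claim 2: The lifts can be chosen so that no chain of at most three links joins a face met by one of them to a face met by another, or to a face met by a reglued slit.

\noindent Proof: There are at most $4^\rho\leq P$ selections, and each cell of $\Sigma$ contains at most $CP^3$ faces. So a face is linked to at most $P^5$ faces, itself included. There are at most $P^8$ lifts and slits in all, and each meets at most $P^4$ faces. Choose the lifts one at a time. At any stage at most $P^{27}$ faces are forbidden, and each face meets at most two lifts of the next arc. By Claim 1 there are at least $q/P^8\geq P^{82}$ lifts to choose from. $\square$

\medskip

Let $X_j$ be obtained from the preimage of $Y_j$ by band sums along the chosen lifts of types (a) and (b). The bands join the curves of each color in the pattern of a tree, so $X_j$ has one component of each color. Let $\alpha_j$ be the single closed curve obtained from $X_j$ by the further band sums of type (c). At most two of these last bands are attached to any component of $X_j$, and at most one is attached to the first component. Pushing each component off to the side with fewer of these bands proves (S3).

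\medskip

\noindent Claim 3: Each of $X_0$, $\alpha_0$ intersects each of $X_1$, $\alpha_1$ efficiently, and (S2) holds.

\noindent Proof: By Claim 2, different bands alter different faces, so consider a single band, lying over an arc from $y$ to $y'$. In its first face, the side through which it leaves is not next to the side on which it starts, since otherwise the second face of the arc would have a side on $y$. So the two parts of the first face outside the band have at least four corners each. The same holds for the last face. An intermediate face is cut into a rectangle inside the band and two parts, each with two new corners and at least two old ones. The faces behind the two ends of the band only gain corners. Hence no bigon appears. All the old crossings survive, so the new curves are essential and have positive intersection numbers.

Let $Z_0$ and $Z_1$ be as in (S2). They determine a selection, where we select all the colors of $Y_j$ if $Z_j=\alpha_j$. The set $Z_0\cup Z_1$ contains the selected curves in $\Sigma$, except for two short open intervals at the ends of each band that was used. Call these intervals \emph{gaps}. Form a graph with the cells as vertices and the gaps as edges. By Claim 2, no cell borders gaps of two different bands. So a cycle in this graph would give a loop that passes once through one or both gaps of a single band, and otherwise stays in cells. Its projection to $S$ consists of at most two arcs running across cells. By Lemma \ref{lem:color}(2) and Lemma \ref{lem:cover}(1), the projection is null-homotopic. However, it crosses one of the distinct curves $y$, $y'$ exactly once, which is impossible.

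The graph is therefore a forest, and the union of the cells and gaps is a disjoint union of open disks. These disks contain the complement of $Z_0\cup Z_1$, so $Z_0$ and $Z_1$ fill. $\square$

\medskip

Now suppose $p\geq 1$, and let $m=\lceil p/2\rceil$. The chosen lift of $\nu$ crosses one strand of each color and is away from all the bands. Push these strands along it into its octagon, as two families of nested fingers. This creates no crossings, and near the center of the octagon it produces a bundle of $L_0$ parallel strands next to a bundle of $L_1$ parallel strands. Push the first bundle completely across the second in $m$ separate places. The bundles now enclose $2m-1$ bigons. Put a marked point in each. If $p$ is even, put the last marked point in a face away from $\nu$. Carry out the same modification on $\alpha_0$ and $\alpha_1$.

No other face is a bigon. The two remaining parts of the octagon have four and six corners. A face between consecutive strands of a bundle is cut into rectangles and two parts with at least four corners each. The faces at the ends of $\nu$ gain corners, and all other new faces are rectangles. So the intersections are still efficient. Any $Z_0$ and $Z_1$ as in (S2) have changed only by isotopy and by pushing one side of a face across another, so their faces are still disks. Each bundle contains a strand of $Z_0\cup Z_1$, so each of the $2m-1$ marked points is alone in a bigon face of $Z_0\cup Z_1$. Thus (S2) holds in the marked surface. The proof of (S3) is unchanged.

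Finally, we count crossings. We have $qn\leq Cq|G|\leq Cg$, so before the band sums each pair of colors meets at most $Cg/(L_0L_1)$ times. All the bands together add at most $2P^{12}\leq g/(L_0L_1)$ crossings. The last step adds $2m\leq p+1\leq g/(L_0L_1)$ crossings for each pair of colors. Hence (S1) holds with $N=Cg$.
\end{proof}

\begin{lemma}\label{lem:all}
Every $\Sigma$ has a seed with $N\leq C\omega$, $N/L_1\leq CU$ and $N^2/(L_0L_1)\leq CV$.
\end{lemma}

\begin{proof}
We may assume $c_0\log g_0\geq 1$. Suppose $g\geq\max\{g_0,p+1\}$. Let $\Lambda=\lfloor c_0\log g\rfloor$ and apply Proposition \ref{prop:seed} with
$$L_1=\min\Big\{\Lambda,\Big\lfloor \frac g{p+1}\Big\rfloor\Big\},\qquad L_0=\min\Big\{\Lambda,\Big\lfloor \frac g{(p+1)L_1}\Big\rfloor\Big\}.$$
Then $g/L_1\leq CU$. Either $L_0=L_1=\Lambda$ or $L_0L_1\geq g/(2p+2)$, and in both cases $g^2/(L_0L_1)\leq CV$.

Otherwise $g\leq p$, or $\Sigma$ is one of finitely many surfaces, so $\omega\leq CU$ and $\omega^2\leq CV$. By \cite{AH} and \cite{AT1}, every $\Sigma$ has a pair of filling curves meeting at most $C\omega$ times. Use this pair as a seed of type $(1,1)$.
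\end{proof}

\begin{theorem}\label{main}
Let $\Sigma$ have genus $g$ and $p$ marked points, with $3g+p\geq 5$. For $k\geq 3$ let
$$F_k=\begin{cases}\omega\, V^{(k-3)/2}&\text{if $k$ is odd,}\\ \omega\, U\, V^{(k-4)/2}&\text{if $k$ is even.}\end{cases}$$
Then $C^{-k}F_k\leq I_k\leq C^kF_k$ for an absolute constant $C$. In particular, if $p=0$, then $I_k$ is within a factor $C^k$ of $g^{k-2}/(\log g)^{k-3}$.
\end{theorem}

\begin{proof}
The lower bound is \eqref{eq:three} for $k=3$. It follows from Lemma \ref{lem:one} for $k=4$, and then from Lemma \ref{lem:two} by induction. For the upper bound, take the seed of Lemma \ref{lem:all} and apply Lemma \ref{lem:chain} with $n=k-2$. The curves $\alpha_0$ and $\gamma_{k-2}$ have distance at least $k$ and meet at most $C^kN\Pi_{k-3}$ times. The factors of $\Pi_{k-3}$ alternate between $N/L_1$ and $N/L_0$, starting with $N/L_1$. Hence $N\Pi_{k-3}\leq C^kF_k$.
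\end{proof}

\section{Optimal Geodesics and the Systole Map}

A single geodesic can realize the bound at all scales. The following corollary improves the estimate $O(g^{k-2})$ for the rays of \cite{AT1}, and by Theorem \ref{main} it is best possible apart from the value of $C$.

\begin{cor}
If $p=0$ and $g$ is sufficiently large, there is a geodesic ray $v_0,v_1,\dots$ in the curve graph such that
$$i(v_j,v_{j+k})\leq C^k\,\frac{g^{k-2}}{(\log g)^{k-3}}\qquad\text{for all $j\geq 0$ and $k\geq 3$.}$$
\end{cor}

\begin{proof}
Take a seed of size $Cg$ with $L_0=L_1=L=\lfloor c_0\log g\rfloor$. A shortest cycle in $H(X_0,X_1)$ gives a curve $v_0$ that misses $X_0$ and meets $X_1$ at most $CL$ times. It cuts at most $CL$ faces in two. Split the corresponding vertices of $H(X_1,X_0)$ in two. The resulting graph still has at least $g$ more edges than vertices. Its shortest cycle gives a curve $v_1$ that misses $X_1$ and $v_0$ and meets $X_0$ at most $CL$ times. This curve is essential, since it follows a closed path without repeated edges in $H(X_1,X_0)$.

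Let $v_{j+1}=\tau_{X_j}(v_{j-1})$. By induction, $v_j$ misses $X_j$ and $v_{j+1}$. Every tail of this sequence is produced in the same way from a homeomorphic copy of the initial data, possibly with the subscripts $0$ and $1$ exchanged. So it suffices to treat $j=0$.

Let $k\geq 2$. By (S2) and Lemma \ref{lem:circle}(1), $v_0$ is behind $X_1$ and $v_k$ is ahead of $X_{k-1}$. By Lemma \ref{lem:step}, every curve within distance $k-2$ of $v_0$ is behind $X_{k-1}$, and so crosses $v_k$. Thus $\dist(v_0,v_k)=k$.

Let $m_l$ be the largest intersection number of $v_0$ with a component of $X_l$. Then $m_1\leq CL$, and \eqref{eq:twist} and (S1) give $m_2\leq CL\cdot g/L^2$. The recursion \eqref{eq:rec} holds for these numbers too, so $m_l\leq(Cg/L)^{l-1}$ for $l\geq 2$. By \eqref{eq:twist},
$$i(v_0,v_k)\leq i(v_0,v_{k-2})+CL\,m_{k-1}.$$
It follows that $i(v_0,v_k)\leq L(Cg/L)^{k-2}$ for $k\geq 3$.
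\end{proof}

\begin{defin}
For a pseudo-Anosov map $f$ of $\Sigma$, let $\lambda(f)$ be its dilatation and let $\ell(f)=\lim_n \dist(x,f^n(x))/n$ be its translation length in the curve graph.
\end{defin}

The infimum of $\log\lambda(f)/\ell(f)$ was known to be comparable to $\log\omega$; see \cite{GHKL} and \cite{AT2}.

\begin{cor}\label{cor:pA}
The infimum of $\log\lambda(f)/\ell(f)$ over all pseudo-Anosov maps of $\Sigma$ differs from $\frac12\log V$ by at most an absolute constant.
\end{cor}

\begin{proof}
For any curves $x$ and $y$ we have $i(x,f^n(y))^{1/n}\to\lambda(f)$; see \cite[Chapter 14]{FM}. Applying Theorem \ref{main} to $x$ and $f^n(x)$ and letting $n\to\infty$ gives $\log\lambda(f)\geq(\frac12\log V-C)\,\ell(f)$.

Conversely, take the seed of Lemma \ref{lem:all} and let $f=\tau_{X_1}\tau_{X_0}$. Then $f(X_0)=X_2$ and $f(X_1)=X_3$, and by induction $f(X_j)=X_{j+2}$. Let $x$ be a component of $X_0$. By (S3), the component $f^n(x)$ of $X_{2n}$ is within distance $2$ of $\gamma_{2n}$. Lemma \ref{lem:chain} now gives $\dist(\alpha_0,f^n(x))\geq 2n$ and $i(\alpha_0,f^n(x))\leq (CV)^n$. Periodic and reducible maps have bounded orbits in the curve graph, so $f$ is pseudo-Anosov, with $\ell(f)\geq 2$ and $\lambda(f)\leq CV$.
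\end{proof}

\begin{defin}
The \emph{systole map} assigns to each point $R$ of the Teichm\"uller space of $\Sigma$ a curve $\sys(R)$ of least hyperbolic length. Let $d_T$ be the Teichm\"uller metric, normalized so that $f$ translates its axis by $\log\lambda(f)$. The \emph{optimal Lipschitz constant} $\kappa$ is the infimum of the numbers $K$ for which $\dist(\sys(R),\sys(R'))-K\,d_T(R,R')$ is bounded above.
\end{defin}

\begin{cor}
We have $|1/\kappa-\frac12\log V|\leq C$. In particular, if $p=0$, then
$$\frac1\kappa=\log g-\log\log g+O(1).$$
\end{cor}

\begin{proof}
Let $x=\sys(R)$ and $y=\sys(R')$. By Maskit's comparison of hyperbolic and extremal lengths \cite{Mas}, $\Ext_R(x)$ and $\Ext_{R'}(y)$ are bounded in terms of $\Sigma$. The standard inequalities
$$i(x,y)^2\leq \Ext_{R'}(x)\Ext_{R'}(y)\leq e^{2d_T(R,R')}\Ext_R(x)\Ext_{R'}(y)$$
show that $\log i(x,y)-d_T(R,R')$ is bounded above. By Theorem \ref{main}, so is $(\frac12\log V-C)\dist(x,y)-d_T(R,R')$. Hence $1/\kappa\geq\frac12\log V-C$. Taking $R$ on the axis of a pseudo-Anosov map $f$ and $R'=f^n(R)$ gives $1/\kappa\leq\log\lambda(f)/\ell(f)$, and Corollary \ref{cor:pA} completes the proof.
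\end{proof}

\begin{rmk}
The exponential rate $V^{1/2}$ has three regimes. It is comparable to $g/\log g$ when $p\leq g/(\log g)^2$, to $\sqrt{pg}$ when $g/(\log g)^2\leq p\leq g$, and to $p$ when $p\geq g$. So for $k\geq 4$ the upper bound $O(\omega^{k-2})$ of \cite{AT1} has the right order exactly along those families of surfaces in which $g/(p+1)$ stays bounded.
\end{rmk}

\end{document}
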